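\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem*{conjecture}{Conjecture}
\newtheorem*{rlemma}{Reduction Lemma}
\newtheorem*{mprop}{Main Proposition}
\newtheorem*{cited}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\epsilon{\varepsilon}
\def\s{\sigma}
\def\b{{\rm b_1}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Taut foliations and the signature of positive braids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Positive braids, signature, taut foliations, L-space conjecture, degeneracy slope}
\subjclass[2020]{57K10, 57K33, 57R30}

\begin{abstract}
We show that $r$-surgery on a non-trivial positive braid knot of genus $g$ carries a taut foliation for every rational $r<2g-1$. This range is predicted by the L-space conjecture and cannot be enlarged. As a consequence, Feller's conjectured signature bound $-\s>g$, which is false as it stands, holds for hyperbolic positive braid knots up to twice the crosscap number.
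\end{abstract}

\maketitle

\section{Introduction}

A braid on $b$ strands is \emph{positive} if it is a product of the Artin generators $a_1,\dots,a_{b-1}$ without inverses. By a \emph{positive braid knot} we mean a non-trivial knot $K$ in $S^3$ that is the closure of such a braid. These knots are fibered~\cite{Stallings}. If the braid has $l$ crossings, the first Betti number of the fiber surface is
\begin{equation}\label{eq:b}
\b(K)=2g(K)=l-b+1 .
\end{equation}
We write $\s(K)$ for the signature, normalized to be $-2$ on the positive trefoil. A curve on the boundary of the knot exterior has \emph{slope} $p/q$ if it represents $p\mu+q\lambda$, where $\mu$ is the meridian and $\lambda$ the Seifert longitude. The result of Dehn surgery with slope $r$ is denoted by $S^3_r(K)$. Foliations are co-oriented and have continuous tangent planes. A foliation is \emph{taut} if every leaf meets a closed transversal.

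Feller proved $-\s\geq\frac1{100}\b$ for positive braids and conjectured
\begin{equation}\label{eq:feller}
\b(K)<-2\s(K)\leq 2\,\b(K),
\end{equation}
where only the first inequality is in question~\cite{Feller}. The factor $\frac1{100}$ was raised to $\frac1{24}$, $\frac18$ and $\frac14$ in~\cite{BDL,Feller4,GreeneLiechti}. Recently, Stanggassinger exhibited hyperbolic positive braid knots that violate~\eqref{eq:feller}; see~\cite{Stanggassinger}. This leaves open whether the conjectured threshold reflects a property of all positive braids.

We show that it does, once~\eqref{eq:feller} is read as a statement about slopes. By the formula of Gordon and Litherland~\cite{GL}, every spanning surface $F$ of $K$, orientable or not, has a boundary slope $r(F)$ with
\begin{equation}\label{eq:GL}
|r(F)+2\s(K)|\leq 2\,\b(F).
\end{equation}
So~\eqref{eq:feller} suggests that small spanning surfaces cannot have slopes much below $\b(K)$. The same threshold appears in the following conjecture, which was put forward by Krishna~\cite{Krishna3,Krishna}.

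\begin{conjecture}
For every positive braid knot $K$ and every rational number $r<\b(K)-1$, the manifold $S^3_r(K)$ carries a taut foliation.
\end{conjecture}

Our main result confirms it.

\begin{thm}\label{thm:fol}
Let $K$ be a positive braid knot of genus $g$. Then $S^3_r(K)$ carries a taut foliation for all rational $r<2g-1$.
\end{thm}

We recall what was known. The L-space conjecture~\cite{BGW,Juhasz} asserts that three properties of an irreducible rational homology sphere are equivalent: it is not a Heegaard Floer L-space, it carries a taut foliation, and its fundamental group is left-orderable. L-spaces carry no taut foliations~\cite{OSgenus,Bowden,KazezRobertsC0}. For a positive braid knot, the surgeries with $r<2g-1$ are not L-spaces, and if some non-trivial surgery is an L-space, then all those with $r\geq 2g-1$ are~\cite{OSrational}. In the other direction, work of Roberts gives taut foliations for $r<1$ when $K$ is hyperbolic~\cite{Roberts}. Krishna proved the conjecture for positive $3$-braids~\cite{Krishna3}, and she reached $r<g+1$ for all positive braid knots with $g\geq2$~\cite{Krishna}. These constructions use branched surfaces.

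By the facts just quoted, the range in Theorem~\ref{thm:fol} is optimal, and we obtain the following.

\begin{corollary}
Let $K$ be a positive braid knot with a non-trivial L-space surgery. Then $S^3_r(K)$ carries a taut foliation if and only if it is not an L-space.\qed
\end{corollary}

We also find left-orderable surgeries arbitrarily close to the threshold.

\begin{corollary}\label{cor:LO}
Let $K$ be a positive braid knot of genus $g$, and let $m$ be a positive integer such that $r=2g-1-\frac1m$ is positive. Then $\pi_1(S^3_r(K))$ is left-orderable.
\end{corollary}

We return to the signature. If $K$ is hyperbolic, its monodromy is freely isotopic to a pseudo-Anosov map. The suspension flow of this map has closed orbits on the boundary of the knot exterior, and their slope $n(K)$ is the \emph{degeneracy slope}. It is the reciprocal of the fractional Dehn twist coefficient. Let $\gamma(K)$ be the smallest first Betti number of a spanning surface of $K$, orientable or not. It is at most the crosscap number.

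\begin{thm}\label{thm:sig}
For every hyperbolic positive braid knot $K$, we have
\[
\b(K)-1\leq n(K)\leq 2\,\b(K)-2
\quad\text{and}\quad
|n(K)+2\s(K)|\leq 4\gamma(K)-2 .
\]
In particular, $-\s(K)>\frac12\b(K)-2\gamma(K)$.
\end{thm}

The upper bound on $n(K)$ is due to Gabai~\cite{Gabai}. Theorem~\ref{thm:sig} says that~\eqref{eq:feller} becomes true, up to an additive constant, when $-2\s$ is replaced by the slope that it approximates.

Both theorems come from a flow that is transverse to the fibration and tangent to a contact structure.

\begin{definition}
Let $K$ be a knot and $k$ an integer. A nowhere vanishing smooth vector field $X$ on $S^3$ is \emph{$k$-adapted} to $K$ if the following hold.
\begin{itemize}
\item[(a)] $X$ preserves a positive volume form $\Omega$.
\item[(b)] There is a positive contact form $\alpha$ on $S^3$ with $\alpha(X)=0$.
\item[(c)] There is a closed $1$-form $\eta$ on $S^3\setminus K$ with $\eta(X)>0$ and $\int_\mu\eta=2\pi$.
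\item[(d)] $K$ has a tubular neighborhood with coordinates $\tau\in\R/L\Z$ and $v=\rho e^{i\vartheta}$, $\rho<\rho_0$, in which
\[
X=\partial_\tau+\partial_\vartheta,\quad \Omega=\rho\,d\tau\wedge d\rho\wedge d\vartheta,\quad \alpha=d(\rho\sin\vartheta)-\rho\cos\vartheta\,d\tau ,
\]
and the curves on which $v$ is a non-zero constant have slope $k$. We orient $K$ by $\tau$ and $\mu$ by $\vartheta$.
\end{itemize}
\end{definition}

Thus $K$ is a closed orbit of $X$ and a Legendrian knot with Thurston--Bennequin number $k$.

\begin{mprop}
Every positive braid knot $K$ has a $(\b(K)-1)$-adapted vector field.
\end{mprop}

The passage from flows to foliations is the content of the next statement.

\begin{rlemma}
Let $X$ be $k$-adapted to a knot $K$, and let $0<r<k$ be rational. Then there is an $X$-invariant exterior $M$ of $K$ such that $X|_M$ extends to a vector field on $S^3_r(K)$ that is transverse to a taut foliation. If $r=k-\frac1m$ for an integer $m$, the Euler class of this foliation vanishes.
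\end{rlemma}

Section~\ref{sec:consequences} derives Theorems~\ref{thm:fol} and~\ref{thm:sig}. Section~\ref{sec:surfaces} compares the slopes of spanning surfaces with the degeneracy slope. The Reduction Lemma is proved in Section~\ref{sec:contact}, and the Main Proposition in Section~\ref{sec:flows}.

We end the introduction with the sources of the method and its limits. The decisive outside input is Massoni's construction of foliations from pairs of contact structures~\cite{Massoni}, which builds on work of Colin and Firmo~\cite{ColinFirmo}. That solutions of a second order differential equation form positive braids is well known in dynamics; see for example~\cite{GVV}. The idea of regarding twice the signature as an approximate slope comes from Davies, Juh\'asz, Lackenby and Toma\v{s}ev~\cite{DJLT}, who use a slope defined by the cusp geometry. Theorem~\ref{thm:sig} improves on the known signature bounds only when $\gamma(K)$ is small compared to $\b(K)$. We do not determine the infimum of $-\s/\b$ over all positive braids.

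\section{From taut foliations to signature}\label{sec:consequences}

Here we deduce the results stated above from the Main Proposition, the Reduction Lemma and the following estimate, which is proved in Section~\ref{sec:surfaces}.

\begin{prop}\label{prop:slope}
Let $K$ be a hyperbolic fibered knot whose degeneracy slope $n$ is an integer. Every connected spanning surface $F$ of $K$ satisfies
\[
|r(F)-n|\leq 2\,\b(F)-2 .
\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:fol} and Corollary~\ref{cor:LO}]
For $0<r<2g-1$, apply the Reduction Lemma to the vector field of the Main Proposition. The slopes $r\leq0$ lie in the range already covered by~\cite{Krishna3,Krishna}. For the corollary, recall that a rational homology sphere that carries a taut foliation with zero Euler class has left-orderable fundamental group~\cite{BoyerHu}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sig}]
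The monodromy of $K$ is a product of positive Dehn twists, so its fractional Dehn twist coefficient is positive~\cite{HKM}. By a theorem of Gabai, $n=n(K)$ is then an integer with $2\leq n\leq 4g-2$; see~\cite{Gabai} and~\cite{KazezRobertsFDTC}.

Assume for a contradiction that $n<2g-1$. Let $X$ be given by the Main Proposition, and apply the Reduction Lemma with $r=n$. The form $\eta$ defines a fibration of the invariant exterior $M$ over the circle, with fibers transverse to $X$. Let $\psi$ be the first return map of $X$ on a fiber $\Sigma$. It is freely isotopic to the pseudo-Anosov monodromy $\varphi$.

A curve of slope $n$ meets $\Sigma$ exactly $n$ times, so $\varphi^n$ preserves each prong of the stable foliation at $\partial\Sigma$. For a pseudo-Anosov map in standard form, such a boundary circle is a fixed point class whose index is minus the number of prongs~\cite[Sections~2 and~3]{JiangGuo}. A fixed point class of non-zero index survives every homotopy. Hence $\psi^n$ has a fixed point in the corresponding class. The orbit of $X$ through this point, followed for $n$ returns, is a loop that is freely homotopic in $M$ to $n\mu+\lambda$.

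In $S^3_n(K)$, this loop is null-homotopic and transverse to a taut foliation. That contradicts Novikov's theorem~\cite{Novikov}, which holds for $C^0$-foliations by~\cite{Solodov}. Thus $n\geq 2g-1$.

Now choose a spanning surface $F$ with $\b(F)=\gamma(K)$. Proposition~\ref{prop:slope} and~\eqref{eq:GL} give $|n+2\s(K)|\leq4\gamma(K)-2$. Therefore
\[
-\s(K)\geq \tfrac n2-2\gamma(K)+1\geq\tfrac12\b(K)+\tfrac12-2\gamma(K).\qedhere
\]
\end{proof}

\section{Spanning surfaces and veering triangulations}\label{sec:surfaces}

For two-sided essential surfaces, inequalities like Proposition~\ref{prop:slope} go back to Gabai~\cite{Gabai}. A spanning surface of least Betti number need be neither two-sided nor essential, so we give a proof by normal surface theory. It uses combinatorial area in the sense of Casson and Lackenby~\cite{Lackenby}.

Let $K$ be as in Proposition~\ref{prop:slope} and let $M$ be its exterior. Let $\Gamma$ be the union of the interior singular orbits of the pseudo-Anosov suspension flow, and let $M^\circ$ be the complement in $M$ of an open tubular neighborhood of $\Gamma$. On each boundary torus of $M^\circ$, the prongs of the stable foliation sweep out a family of parallel closed curves, the \emph{degeneracy locus}. For a curve $C$ in $\partial M^\circ$, let $\Delta(C)$ be its geometric intersection number with this locus. A meridian of $\Gamma$ has $\Delta\geq3$, since it crosses every prong. A curve of slope $p/q$ on $\partial M$ has $\Delta\geq|p-qn|$.

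The manifold $M^\circ$ carries Agol's veering triangulation~\cite{Agol}. This is an ideal triangulation whose edges $e$ have colors $c(e)=\pm1$. We need two of its properties; see~\cite[Section~2]{FGveering} and~\cite{Gueritaud}.
\begin{itemize}
\item[(V1)] Every tetrahedron has a pair of opposite edges, its \emph{diagonals}, such that the remaining four edges alternate in color.
\item[(V2)] Color the vertices of the induced triangulation of $\partial M^\circ$ like the edges that end there. On each torus, the sides joining vertices of equal color form disjoint simple closed curves, the \emph{ladderpoles}, that contain all vertices. Their colors alternate, and their union is isotopic to two parallel copies of the degeneracy locus.
\end{itemize}

We truncate the tetrahedra, so that each has four hexagonal faces and four triangular faces in $\partial M^\circ$. The word \emph{edge} is reserved for the long sides of the hexagons. A properly embedded surface is \emph{normal} if it meets the truncated tetrahedra in discs and the faces in arcs, no arc has both ends on the same side of its face, and no arc joins adjacent sides of a hexagon.

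\begin{lemma}\label{lem:normal}
Every normal surface $S$ in $M^\circ$, orientable or not, satisfies $\sum_C\Delta(C)\leq-2\chi(S)$, where $C$ runs over the components of $\partial S$.
\end{lemma}

\begin{proof}
For an edge $e$ of a tetrahedron, let $w(e)$ count those of its four neighboring edges that have the color of $e$. By (V1), $w=2$ on the diagonals, and on any other edge $w$ counts the diagonals of its color. So $w\leq2$, opposite edges have the same weight, and the three weights at a vertex add up to $4$. The weights around an edge of the triangulation add up to $8$: by (V2), each of its two ends lies on two ladderpole sides, and each side lies in two triangles.

Let $D$ be a disc of $S$ in a tetrahedron. Suppose that $\partial D$ has $j$ arcs in $\partial M^\circ$ and crosses edges $e_1,\dots,e_d$. Put
\[
A(D)=4j-8+\sum_{i=1}^d\bigl(4-w(e_i)\bigr).
\]
Give $D$ the angle $\frac\pi4w(e_i)$ at $e_i$ and right angles at its $2j$ other corners. The Gauss--Bonnet formula yields $\sum_DA(D)=-8\chi(S)$.

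Next we assign a number $c(P)\in[-1,1]$ to each point $P$ where $\partial S$ meets a short side of a hexagon. Consider the arc of $S$ in this hexagon that starts at $P$. If it ends on another short side, it is parallel to an edge $e$, and we put $c(P)=c(e)$. Otherwise it ends on the opposite edge, and we let $c(P)$ be the average color of the two edges adjacent to the side containing $P$.

If $P$ lies on a ladderpole, then $c(P)$ is the color of that ladderpole. By (V2), a component $C$ of $\partial S$ runs from one ladderpole to the next at least $2\Delta(C)$ times. Hence the total variation of $c$ along $C$ is at least $4\Delta(C)$. Let $V(D)$ be the sum of $|c(P)-c(P')|$ over the $j$ arcs $PP'$ of $D$ in $\partial M^\circ$. It suffices to prove $V(D)\leq A(D)$.

If $j+d\geq4$, then $A(D)\geq4j+2d-8\geq 2j\geq V(D)$. Normality leaves five other cases. We number the vertices of the tetrahedron suitably by $1,2,3,4$.

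\textbullet\quad If $(j,d)=(0,3)$, then $D$ surrounds a vertex, and $A(D)=V(D)=0$.

\textbullet\quad If $(j,d)=(2,0)$, then both hexagon arcs are parallel to the same edge, and $A(D)=V(D)=0$.

\textbullet\quad If $(j,d)=(3,0)$, then $A(D)=4$. Here $V(D)$ is the total variation of a cyclic sequence of three signs, so it is at most $4$.

\textbullet\quad If $(j,d)=(1,2)$, then $\partial D$ passes through the triangle at $1$ and crosses the edges $23$ and $24$. We find $A(D)=w(12)$ and $V(D)=\frac12|c(13)-c(14)|\leq1$. If $V(D)\neq0$, then $13$ or $14$ has the color of $12$, so $w(12)\geq1$.

\textbullet\quad If $(j,d)=(2,1)$, then $\partial D$ has an arc parallel to $12$ and crosses $34$. We find $A(D)=4-w(12)$ and
\[
V(D)=\Bigl|c(12)-\frac{c(13)+c(14)}2\Bigr|+\Bigl|c(12)-\frac{c(23)+c(24)}2\Bigr|=4-w(12).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slope}]
Consider the connected, properly embedded surfaces $S$ in $M^\circ$ whose boundary curves are all essential and which have exactly one boundary curve on $\partial M$, of slope $r(S)=p/q$ with $q$ odd. Let $m(S)$ be the number of boundary curves that are meridians of $\Gamma$, and put $x(S)=-\chi(S)-m(S)$. We claim that
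\begin{equation}\label{eq:x}
|r(S)-n|\leq 2x(S).
\end{equation}
This implies the proposition: if $F$ is transverse to $\Gamma$, then $S=F\cap M^\circ$ is such a surface, with $x(S)=\b(F)-1$.

Assume that~\eqref{eq:x} fails, and choose a counterexample $S$ of maximal Euler characteristic.

Suppose that $S$ has a compressing disc. If its boundary does not separate $S$, compression lowers $x$. If it does, let $S'$ be the part of $S$ that misses $\partial M$, and replace $S'$ by the disc. This changes $x$ by $\chi(S')+m(S')-1$, which is at most $0$ because $S'$ still has boundary after its meridians are capped off. In both cases $\chi$ increases and the slope is unchanged, a contradiction.

Suppose that $S$ has a boundary compressing disc. Since $S$ has no compressing disc, it meets $\partial M^\circ$ in a spanning arc of an annulus of $\partial M^\circ\setminus\partial S$. There are two cases.

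If the arc joins two different boundary curves, these do not lie on $\partial M$. Boundary compression merges them into an inessential curve, which we cap off. Then $\chi$ increases by $2$ and $m$ drops by at most $2$, so we again have a counterexample.

If the arc joins the two sides of a single boundary curve, boundary compression replaces this curve by one whose slope has distance $2$ from it, and $\chi$ increases by $1$. If this happens at $\Gamma$, then $m$ drops by at most $1$, so $x$ does not increase. If it happens on $\partial M$, then $x$ drops by $1$, the denominator of the slope remains odd, and $r(S)$ changes by at most $2$. Either way we have a counterexample of larger Euler characteristic.

So $S$ has neither kind of disc. As $M^\circ$ is irreducible with incompressible boundary, Haken's procedure isotopes $S$ to a normal surface; see~\cite[Section~2]{FGangled}. The procedure involves only embedded discs, so it applies to one-sided surfaces. Lemma~\ref{lem:normal} now gives
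\[
|r(S)-n|+2m(S)\leq|p-qn|+2m(S)\leq-2\chi(S),
\]
which is~\eqref{eq:x}.
\end{proof}

\section{Contact structures and taut foliations}\label{sec:contact}

We first state two theorems from the literature, and then prove the Reduction Lemma. Let $Y$ be a closed, connected, oriented $3$-manifold. A plane field $\ker\omega$ on $Y$ is a \emph{positive confoliation} if $\omega\wedge d\omega\geq0$, and a \emph{negative confoliation} if $\omega\wedge d\omega\leq0$.

\begin{cited}[Eliashberg--Thurston {\cite[Theorem~2.4.1]{ET}}]
If $Y\neq S^1\times S^2$, then every smooth positive (negative) confoliation on $Y$ can be $C^0$-approximated by positive (negative) contact structures.
\end{cited}

\begin{cited}[Massoni {\cite[Theorem~A]{Massoni}}]
Let $\xi_+$ and $\xi_-$ be a positive and a negative co-oriented contact structure on $Y$, both positively transverse to a smooth vector field $X$. If they are tight, then $Y$ has a $C^0$-foliation transverse to $X$.
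\end{cited}

We use them in the following form.

\begin{lemma}\label{lem:pair}
Let $X$ be a volume preserving vector field on a rational homology sphere $Y$. If $X$ is transverse to a smooth positive and to a smooth negative confoliation, then $X$ is transverse to a taut foliation.
\end{lemma}

\begin{proof}
Approximate the confoliations by contact structures $\xi_\pm$ that are still transverse to $X$, and co-orient these by $X$. If $\Omega$ is the invariant volume form, then $\iota_X\Omega$ is closed and positive on $\xi_+$ and $\xi_-$. Choose a $1$-form $\nu$ with $\nu(X)>0$. For small $\delta>0$, the form $\iota_X\Omega+\delta\,d(s\nu)$ on $[-1,1]\times Y$ gives a weak symplectic filling of $(Y,\xi_+)\sqcup(-Y,\xi_-)$. So both structures are tight; see~\cite[Section~3.2]{ET}. Massoni's theorem provides a foliation transverse to $X$. It is taut by Poincar\'e recurrence.
\end{proof}

\begin{proof}[Proof of the Reduction Lemma]
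The positive confoliation will come from $\alpha$ and the negative one from $\eta$. We modify both near $K$ until they agree with the linear foliation of slope $r$.

Use the coordinates in (d). For a constant $a>0$, the kernel of $d\tau+a\,d\vartheta$ cuts the tori $\{\rho=\text{const}\}$ in lines of slope $k-\frac L{2\pi a}$. Thus the slopes $0$ and $r$ belong to the constants
\[
a_0=\frac L{2\pi k}\;<\;a_r=\frac{L}{2\pi(k-r)} .
\]

\emph{The positive confoliation.} Choose a $1$-form $\nu$ on $S^3$ with $\nu(X)>0$ and $\nu=d\tau$ for $\rho\leq\rho_0/2$. For small $\epsilon\in(0,\rho_0/2)$, the form $\alpha+\epsilon\nu$ is a positive contact form, and it is positive on $X$. For $\rho<\epsilon$, it is a positive multiple of $d\tau+B$, where
\[
B=\frac{d(\rho\sin\vartheta)}{\epsilon-\rho\cos\vartheta}.
\]
The contact condition says $dB>0$, and positivity on $X$ says $B(\partial_\vartheta)>-1$. The mean value of $B(\partial_\vartheta)$ on the circle of radius $\rho$ is
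\[
a(\rho)=\frac{\epsilon}{\sqrt{\epsilon^2-\rho^2}}-1 .
\]
On $(0,\epsilon)$ we have $a>0$ and $a'>0$, and $a(\rho)\to\infty$ as $\rho\to\epsilon$. Choose $0<\rho_1<\rho_2<\rho_3<\epsilon$ with $a(\rho_1)>a_r$, and put $M=S^3\setminus\{\rho<\rho_1\}$. Let $\kappa\colon[\rho_2,\rho_3]\to[0,1]$ be smooth, equal to $0$ near $\rho_2$ and to $1$ near $\rho_3$.

Integrating $B(\partial_\vartheta)-a$ with respect to $\vartheta$, we write
\[
B=a\,d\vartheta+d\Phi+\Psi\,d\rho
\]
with smooth functions $\Phi$ and $\Psi$ of $(\rho,\vartheta)$. For $\rho_2\leq\rho\leq\rho_3$, replace $B$ by
\[
B_\kappa=a\,d\vartheta+d(\kappa\Phi)+\kappa\Psi\,d\rho .
\]
Then
\begin{align*}
dB_\kappa&=(1-\kappa)\,a'\,d\rho\wedge d\vartheta+\kappa\,dB>0,\\
B_\kappa(\partial_\vartheta)&=(1-\kappa)\,a+\kappa B(\partial_\vartheta)>-1 .
\end{align*}
So $d\tau+B_\kappa$ is still a positive contact form that is positive on $X$. For $\rho_1\leq\rho\leq\rho_2$, continue it by $d\tau+a_+(\rho)\,d\vartheta$, where $a_+$ is non-decreasing, equals $a$ near $\rho_2$, and equals $a_r$ near $\rho_1$. We obtain a positive confoliation on $M$ transverse to $X$.

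\emph{The negative confoliation.} Near $K$, the form $\eta$ has the same periods as $\eta'=d\vartheta+a_0^{-1}d\tau$, so $\eta=\eta'+df$ for a function $f$. For $\rho_2\leq\rho\leq\rho_3$, replace $\eta$ by the closed form $\eta'+d(\kappa f)$. Since $d\rho(X)=0$, its value on $X$ is $(1-\kappa)\eta'(X)+\kappa\,\eta(X)>0$. For $\rho_1\leq\rho\leq\rho_2$, continue its kernel by the kernel of $d\tau+a_-(\rho)\,d\vartheta$, where $a_-$ equals $a_0$ near $\rho_2$ and $a_r$ near $\rho_1$. As $a_0<a_r$, we can choose $a_-$ non-increasing. We obtain a negative confoliation on $M$ transverse to $X$.

\emph{Filling.} Near $\partial M$, both confoliations equal $\ker(d\tau+a_r\,d\vartheta)$. Since $r$ is rational, there are linear coordinates $(\tau',\vartheta')\in(\R/2\pi\Z)^2$ on the torus such that $d\tau'$ is a positive multiple of $d\tau+a_r\,d\vartheta$. Gluing the solid torus $\{(\tau',\rho e^{i\vartheta'}):\rho\leq\rho_1\}$ to $M$ produces $S^3_r(K)$. Both confoliations extend as $\ker d\tau'$. Near $\partial M$, the field $X$ is a constant combination of $\partial_{\tau'}$ and $\partial_{\vartheta'}$ with $d\tau'(X)>0$, and $\Omega$ is a constant multiple of $\rho\,d\tau'\wedge d\rho\wedge d\vartheta'$. So $X$ and $\Omega$ extend by the same formulas, and Lemma~\ref{lem:pair} gives the foliation.

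\emph{The Euler class.} The tangent bundle of the foliation is isomorphic to the normal bundle of $X$. Over $M$, the co-oriented plane field $\ker\alpha$ defines a nowhere vanishing section $W$ of this bundle. By (d), $W$ makes the angle $-\vartheta$ with $\partial_\rho$ along $\partial M$. Write $r=p/q$ in lowest terms with $q>0$, and co-orient a meridian disc of the new solid torus by $X$. Its boundary points in the direction $\partial_\vartheta-a_r\partial_\tau$, so $\vartheta$ has degree $kq-p$ on it. As $\partial_\rho$ has index $1$ on this disc, $W$ has index $1-(kq-p)$. For $r=k-\frac1m$, this is zero. Then $W$ extends without zeros over the disc, and hence over the remaining ball.
\end{proof}

\section{Flows for positive braids}\label{sec:flows}

It remains to prove the Main Proposition. We realize the strands of a positive braid as solutions of a perturbed harmonic oscillator. Convexity of the Hamiltonian in the momentum then yields both the positive linking in (c) and the contact condition in (b).

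Let $K$ be the closure of a positive braid $\beta$ with $b$ strands and $l$ crossings. After a positive stabilization, we may assume $b\geq3$. Every generator occurs in $\beta$, since $K$ is a knot.

\begin{lemma}\label{lem:diagram}
There are smooth functions $y_1,\dots,y_b\colon\R\to\R$, permuted by the shift $t\mapsto t+1$, whose graphs cross transversally and form the projection of the closed braid to $\R/\Z\times\R$, such that the functions $f_j=\ddot y_j+y_j$ satisfy the following.
\begin{itemize}
\item[(i)] For all $t$, we have $\max_jy_j(t)\geq1$ and $\min_jy_j(t)\leq-1$.
\item[(ii)] There is $\delta>0$ such that, on the support of $f_j$, we have $|y_j|<1-\delta$ and $|y_j-y_{j'}|>2\delta$ for all $j'\neq j$.
\item[(iii)] All $f_j$ vanish on some open interval $I$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a graph \emph{harmonic} if it solves $\ddot y=-y$. Choose heights $-1=h_1<\dots<h_{b-1}=1$. Place the crossings at distinct times, those of the generator $a_m$ at height $h_m$. Join consecutive crossings at height $1$ by harmonic arcs. These span time intervals of length at most $1<\pi$, so they lie in $\{y\geq1\}$ and have non-zero slope at their ends. Prolong them a little beyond the crossings. Do the same at height $-1$, and draw every other crossing with two short harmonic arcs. Finally, connect the loose ends by smooth graphs inside the strips $h_m<y<h_{m+1}$, and make these graphs harmonic over a short interval $I$.
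\end{proof}

We identify $V=\R/\Z\times\C$, with coordinates $t$ and $z=x+iy$, with the complement of the axis $\{w_1=0\}$ in $S^3\subset\C^2$ by
\[
(w_1,w_2)=\frac{(e^{2\pi it},\,z)}{\sqrt{1+|z|^2}} .
\]
The orientation of $S^3$ is then given by $dt\wedge dx\wedge dy$. Put $z_j=\dot y_j+iy_j$. At a crossing of the graphs of $y_j$ and $y_{j'}$, the difference $z_j-z_{j'}$ is real and non-zero, and its argument has derivative $1$. So every crossing is positive, and the curves $t\mapsto(t,z_j(t))$ trace out $K$.

\begin{proof}[Proof of the Main Proposition]
Let $\psi\colon\R\to\R$ be smooth, supported in $[-\delta,\delta]$, and equal to the identity near $0$. Put
\[
U(t,y)=\sum_{j=1}^b f_j(t)\,\psi\bigl(y-y_j(t)\bigr).
\]
By (ii), $U$ is supported in $\{|y|<1\}$ and equals $f_j\cdot(y-y_j)$ near the graph of $y_j$. Choose a compactly supported smooth function $\zeta(x)$ that equals $1$ near all values of the $\dot y_j$ and varies so slowly that $|\zeta''U|<1$. Choose $R$ such that $\{|z|<R\}$ contains $K$ and the support of $\zeta U$. Let $h\colon[0,\infty)\to\R$ be smooth with $h''\geq1$, with $h(s)=s^2/2$ for $s\leq R$, and with $h'(s)=2\pi s$ for large $s$. Define
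\[
H=h(|z|)-\zeta(x)\,U(t,y)
\quad\text{and}\quad
X=\partial_t-H_y\,\partial_x+H_x\,\partial_y .
\]
By construction,
\begin{equation}\label{eq:convex}
H_{xx}>0\quad\text{on all of }V.
\end{equation}

Near $z_j(t)$, the flow equation reads $\dot z=iz+f_j$, and $z_j$ solves it. So $K$ is a closed orbit, and the difference $u=z-z_j(t)$ satisfies $\dot u=iu$ near $K$. Where $|y|\geq1$ or $|z|\geq R$, the flow rotates $z$ about $0$ with angular speed $h'(|z|)/|z|\geq1$. For large $|z|$ it is the Hopf flow, so $X$ extends to a smooth, nowhere vanishing vector field on $S^3$. We check the four conditions.

\emph{Condition} (a). The flow preserves $dt\wedge dx\wedge dy$, and it preserves $|z|$ where $|z|\geq R$. Multiply this form by a positive function of $|z|$ that equals $1$ for $|z|\leq R$ and makes it the round volume form near the axis. The result is an invariant volume form on $S^3$.

\emph{Condition} (c). Let $(t,z(t))$ be an orbit in $V\setminus K$. At a time when $y=y_j$, we have
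\[
\dot y-\dot y_j=H_x(t,x,y_j)-H_x(t,\dot y_j,y_j).
\]
By~\eqref{eq:convex}, this has the sign of $x-\dot y_j$, which is non-zero. Hence $\arg(z-z_j)$ passes through $\pi\Z$ only in the increasing direction. If the graphs of $y$ and $y_j$ meet $N_j$ times during some time interval, then $\arg(z-z_j)$ increases by at least $\pi(N_j-1)$ on that interval.

The graph of $y$ meets the diagram in every time interval of length $4$. Indeed, the bounded regions of the diagram have width at most $1$, because every generator occurs. In the two unbounded regions we have $|y|\geq1$ by (i). There $z$ rotates with angular speed at least $1$, so it cannot stay for time $\pi$.

Thus the closed form $\sum_jd\arg(z-z_j)$ has integral at least $\pi(\lfloor T/4\rfloor-b)$ over every orbit segment of duration $T$. For large $|z|$, it differs from $b\,d\arg w_2$ by the differential of the bounded function $\sum_j\arg(1-z_j/z)$. Cutting off this function, we obtain a smooth closed form $\eta_0$ on $S^3\setminus K$ with $\int_\mu\eta_0=2\pi$. If $T$ is large, $\eta_0$ has integral at least $1$ over all orbit segments of duration $T$ in $V\setminus K$, and by continuity also over those on the axis. Following Schwartzman~\cite{Schwartzman}, we average over the flow $\Theta_s$ of $X$:
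\[
\eta=\frac1T\int_0^T\Theta_s^*\eta_0\,ds .
\]
This form is closed, is cohomologous to $\eta_0$, and satisfies $\eta(X)\geq 1/T$.

\emph{Condition} (b). Let $\phi_0\colon\R\to\R$ be smooth and non-increasing, with $\phi_0(t+1)=\phi_0(t)-2\pi$ and with $\phi_0(t)\in2\pi\Z$ for $t\notin I+\Z$. Let $\kappa(|z|)\in[0,1]$ be a cut-off function that is $0$ for $|z|\leq R$ and $1$ for large $|z|$. Put
\[
\phi=(1-\kappa)\,\phi_0(t)-2\pi\kappa\,t ,\qquad W=e^{i\phi},\qquad
\alpha=\im\Bigl(e^{-i\phi}\bigl(dz-i\nabla H\,dt\bigr)\Bigr),
\]
where $\nabla H=H_x+iH_y$. Both $W$ and $\alpha$ are well defined on $V$. Regard $W$ as a vector field tangent to the planes $\{t=\text{const}\}$. Then $(X,W,iW)$ is a positive frame with $\alpha(X)=\alpha(W)=0$ and $\alpha(iW)=1$. Therefore
\[
(\alpha\wedge d\alpha)(X,W,iW)=-\alpha([X,W])=\Hess H(W,W)-X\phi ,
\]
where the Hessian is taken in the variables $x$ and $y$.

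Since the flow preserves $\kappa$, we have $X\phi=\partial_t\phi\leq0$. If $t\in I+\Z$ or $|z|\geq R$, then $H=h(|z|)$ nearby, and its Hessian is positive definite. At all other points $W=\partial_x$, and $\Hess H(W,W)>0$ by~\eqref{eq:convex}. So $\alpha$ is a positive contact form on $V$. For large $|z|$,
\[
\alpha=\im\bigl(e^{2\pi it}(dz-2\pi iz\,dt)\bigr)=(1+|z|^2)\,\im(w_1\,dw_2-w_2\,dw_1).
\]
The form $\im(w_1\,dw_2-w_2\,dw_1)$ is a contact form on all of $S^3$. Hence $\alpha$ extends to a positive contact form on $S^3$ after it is rescaled near the axis.

\emph{Condition} (d). Parametrize $K$ by $s\mapsto(s,z_1(s))$ with $s\in\R/b\Z$. In the coordinates $s$ and $u=z-z_1(s)$ near $K$, we have $\dot s=1$, $\dot u=iu$ and $\alpha=\im(e^{-i\phi_0}(du-iu\,ds))$. Set
\[
\tau=s-\phi_0(s),\qquad v=e^{-i\phi_0(s)}u,\qquad L=b\,(1+2\pi).
\]
Then $\alpha=\im(dv-iv\,d\tau)$, as required, and $X=(1-\phi_0')(\partial_\tau+\partial_\vartheta)$. Divide $X$ by a positive function that equals $1-\phi_0'$ near $K$, and multiply the volume form by the same function. This preserves (a), (b) and (c), and brings $X$ and $\Omega$ into the form stated in (d).

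Finally, the slope $k$ is the linking number of $K$ with its push-off in the direction $e^{i\phi_0}$. The sum of $\int_0^1d\arg(z_j-z_{j'})$ over all ordered pairs $j\neq j'$ equals $2\pi l$, and the direction $e^{i\phi_0}$ makes one clockwise turn along each of the $b$ strands. By~\eqref{eq:b}, we conclude that
\[
k=l-b=\b(K)-1.\qedhere
\]
\end{proof}

\end{document}
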